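\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\dvol}{\operatorname{dVol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ddb}{i\partial\bar\partial}

\title[A uniform Proportionality Principle]{A uniform Proportionality Principle for non-positively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Euler characteristic, the canonical volume and the integral foliated simplicial volume of a closed non-positively curved K\"ahler manifold agree, up to sign and to factors depending only on the dimension. Hence the Euler characteristic bounds the simplicial volume. When non-zero, it also bounds all Betti numbers and determines the manifold up to finitely many diffeomorphism types.
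\end{abstract}

\maketitle

\section{Introduction and outline of the paper}

The simplicial volume $\|M\|$ of a closed oriented manifold is the $\ell^1$-seminorm of its real fundamental class \cite{G}. It is a homotopy invariant, and one of its main links with geometry is the Proportionality Principle:

\begin{theorem}[\cite{G}]\label{classical}
Among closed Riemannian manifolds, the ratio $\|M\|/\vol M$ depends only on the isometry type of the universal covering.
\end{theorem}

For the Lipschitz simplicial volume of complete manifolds of finite volume, the same statement was proved by L\"oh and Sauer in non-positive curvature \cite{LS}, by Strza{\l}kowski under an upper curvature bound \cite{St}, and by Franceschini in general \cite{F}. Theorem \ref{classical} has an older companion, due to Hirzebruch \cite{H}: the Chern numbers of the compact quotients of a bounded symmetric domain are proportional to the volume. For such quotients, then, the simplicial volume, the Euler characteristic and the other Chern numbers are multiples of one invariant.

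In all these results the constant is attached to a fixed universal covering. If the isometry group of the covering is discrete, they only express multiplicativity under finite coverings. One would like to know which relations survive when nothing is prescribed except the \emph{sign} of the curvature. For a closed non-positively curved manifold $M$, three questions of this kind have received much attention.
\begin{enumerate}
\item[(a)] Does $\|M\|=0$ imply $\chi(M)=0$? Gromov asked this for all aspherical manifolds \cite{G93}.
\item[(b)] Does $\chi(M)=0$ imply $\|M\|=0$? Connell, Ruan and Wang conjectured this in dimension four \cite{CRW}.
\item[(c)] Does negative Ricci curvature imply $\|M\|>0$? This is a conjecture of Gromov \cite{G}.
\end{enumerate}
In dimension four, (a) was settled by Kim and Wan \cite{KW}, and (b) by Kim, Lai and Wan \cite{KLW}. Question (a) also has a positive answer for manifolds with an immersed straightening \cite{BFR}. Question (b) has a negative answer in dimension six, as a product of two hyperbolic $3$-manifolds shows. Connell and Wang proved (c) in dimension three, and in every dimension under a stronger curvature assumption \cite{CW}. In order to attack (a), Gromov proposed the \emph{integral foliated simplicial volume} $\|M\|_\F\ge\|M\|$, whose definition we recall in Section \ref{s2}.

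We show that for K\"ahler manifolds the whole proportionality survives in every dimension, up to universal constants, if $\|M\|$ is replaced by $\|M\|_\F$. Let $K_M$ be the canonical class, and let $K_M^m$ be its top self-intersection, the \emph{canonical volume}. Let $\vol_{\Ric}(M)$ be the infimum of the volumes of all Riemannian metrics $g'$ on $M$ with $\Ric_{g'}\ge -g'$.

\begin{theorem}[Main theorem]\label{main}
Let $M$ be a closed K\"ahler manifold of complex dimension $m$ and non-positive sectional curvature. Then
\begin{equation}\label{maineq}
(-1)^m\chi(M)\ \le\ K_M^m\ \le\ \Big(\frac{m(3m-1)}2\Big)^{m-1}(-1)^m\chi(M).
\end{equation}
Moreover, there is a constant $C_m$, depending only on $m$, such that each of the numbers
$$
|\chi(M)|,\quad |c_{i_1}\cdots c_{i_s}[M]|,\quad \|M\|_\F,\quad \vol_{\Ric}(M),\quad \int_M\sqrt{\det\Ric}\ \dvol
$$
(where $i_1+\dots+i_s=m$) is at most $C_m$ times each of the others. In particular,
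$$\|M\|\le C_m\,|\chi(M)|.$$
\end{theorem}

No pinching is assumed, and flats are allowed. For $m\ge2$ exact proportionality cannot hold: the ratio $K_M^m/|\chi(M)|$ is $m!$ for products of hyperbolic curves and $(m+1)^{m-1}$ for quotients of the ball.

\begin{cor}\label{cor}
Let $(M,g)$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $\chi(M)=0$, then $\|M\|=\|M\|_\F=0$.
\item We have $\chi(M)\neq0$ if and only if $\|M\|_\F>0$, and this happens if and only if $\Ric$ is negative definite at some point.
\item If $\Ric\le-\lambda g$ with $\lambda>0$, then $\lambda^m\vol M\le C_m\min\{|\chi(M)|,\|M\|_\F\}$.
\end{enumerate}
\end{cor}

Thus for K\"ahler metrics (b) holds in every dimension with a linear estimate, and so does the integral foliated version of (c). We do \emph{not} prove a lower bound for the real simplicial volume $\|M\|$. For that invariant our theorem gives the upper bound, and it reduces the K\"ahler case of (c) to (a).

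The Euler characteristic also controls the topology of $M$, as the volume does in the finiteness theorems for locally symmetric spaces:

\begin{theorem}\label{finite}
Let $M$ be as in Theorem \ref{main}, with $\chi(M)\ne0$. Then the rank of $\pi_1(M)$ and the sum of the Betti numbers of $M$ over any field are at most $C'_m|\chi(M)|$, where $C'_m$ depends only on $m$. For all $m$ and $N$, the manifolds as in Theorem \ref{main} with $0<|\chi(M)|\le N$ belong to finitely many diffeomorphism types.
\end{theorem}

Let us compare \eqref{maineq} with earlier work. Its left half is due to Demailly, Peternell and Schneider \cite{DPS}, so our contribution is the right half. For $m=2$ the latter follows, with the better constant $3$, from the Miyaoka--Yau inequality. Gromov proved that $(-1)^m\chi(M)>0$ in negative curvature \cite{G91}. Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ} extended his $L^2$-vanishing theorem to non-positive curvature. The closest predecessor of our method is a paper by P.~Li \cite{Li}, who combined Gromov's theorem with the identities of Libgober and Wood \cite{LW} to bound certain Chern numbers of K\"ahler hyperbolic manifolds from below. We use the first of these identities in the opposite direction, and propagate the resulting estimate by means of the Hodge--Riemann relations of Ross and Toma \cite{RT}.

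As a by-product, we show that the universal covering of $M$ carries a bounded strictly plurisubharmonic function whenever $K_M^m>0$ (see Theorem \ref{key}).

\section{Basic definitions and strategy of the proof}\label{s2}

Manifolds are connected and of positive dimension, unless the context says otherwise. Let $M$ be a closed oriented $n$-manifold with fundamental group $\Gamma$ and universal covering $X$.

\begin{dfn}[see \cite{Sch}]
Let $\Gamma$ act on a standard probability space $(Z,\mu)$, preserving the measure. A \textbf{parametrized fundamental cycle} is a cycle
$$\sum_j f_j\otimes\sigma_j\ \in\ L^\infty(Z;\Z)\otimes_{\Z\Gamma}C_n(X;\Z)$$
which is homologous to an integral fundamental cycle of $M$. The \textbf{integral foliated simplicial volume} $\|M\|_\F$ is the infimum of $\sum_j\int_Z|f_j|\,d\mu$ over all such actions and cycles.
\end{dfn}

\begin{theorem}[\cite{Sch}, \cite{BS}]\label{fol}
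We have $\|M\|\le\|M\|_\F$ and $|\chi(M)|\le2^{n+1}\|M\|_\F$. If $M$ is smooth and aspherical, then $\|M\|_\F\le A_n\vol_{\Ric}(M)$, where $A_n$ depends only on $n$.
\end{theorem}

The first two inequalities are in \cite{Sch}. In \cite{BS}, $\|M\|_\F$ is bounded by a multiple of the volume, given an upper bound on the volumes of the unit balls of $X$. Bishop's inequality provides such a bound when $\Ric_{g'}\ge-g'$. For $\|M\|$ in place of $\|M\|_\F$, the last estimate is the Main Inequality of \cite{G}.

We will use the following positivity property of nef vector bundles.

\begin{theorem}[\cite{DPS}]\label{dps}
Let $E$ be a nef vector bundle on a closed K\"ahler manifold $Y$ of complex dimension $d$. If $s(E)$ is a Schur polynomial of degree $j$ in the Chern classes of $E$, and $h$ is a nef class, then $\int_Ys(E)h^{d-j}\ge0$. In particular, if $i_1+\dots+i_s=d$, then
$$0\le\int_Yc_d(E)\le\int_Yc_{i_1}(E)\cdots c_{i_s}(E)\le\int_Yc_1(E)^d.$$
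\end{theorem}

The displayed inequalities follow from the first assertion by Pieri's formula.

From now on, $(M,g,J)$ is as in Theorem \ref{main}. We denote by $\omega$ its K\"ahler form and by $\rho$ its Ricci form, so that $-\rho\ge0$ represents $2\pi K_M$. The eigenvalues of the Ricci endomorphism come in pairs. Hence $(-\rho)^m=\sqrt{\det\Ric}\;\omega^m$, and
\begin{equation}\label{ricci}
\int_M\sqrt{\det\Ric}\ \dvol=\frac{(2\pi)^m}{m!}\,K_M^m .
\end{equation}
The bisectional curvature of $M$ is non-positive, so the holomorphic cotangent bundle $\Omega_M$ is nef.

\begin{dfn}
For $0\le i,p\le m$ we set
$$\gamma_i=\int_Mc_i(\Omega_M)\,K_M^{m-i},\qquad a_p=(-1)^{m-p}\chi(M,\Omega_M^p).$$
\end{dfn}

Since $c_1c_i-c_{i+1}$ is a Schur polynomial for $i\geq1$, Theorem \ref{dps} gives
\begin{equation}\label{chain}
K_M^m=\gamma_0=\gamma_1\ge\gamma_2\ge\dots\ge\gamma_m=(-1)^m\chi(M)\ge0 .
\end{equation}
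By Serre duality and the Hodge decomposition,
\begin{equation}\label{serre}
a_p=a_{m-p},\qquad a_0+\dots+a_m=\gamma_m .
\end{equation}

\begin{theorem}[\cite{CX}, \cite{JZ}]\label{singer}
Every square-integrable harmonic form on $X$ of degree different from $m$ vanishes.
\end{theorem}

By Atiyah's $L^2$-index theorem \cite{A}, it follows that $a_p$ is the von Neumann $\Gamma$-dimension of the space of square-integrable harmonic $(p,m-p)$-forms on $X$. Therefore
\begin{equation}\label{sign}
a_p\ge0\qquad\text{for every }p,
\end{equation}
and $a_m>0$ as soon as $X$ carries a non-zero square-integrable holomorphic $m$-form.

\subsection*{Strategy of the proof}
We have to show that the two ends of the chain \eqref{chain} are comparable. Suppose first that $\gamma_m>0$. By \eqref{serre} and \eqref{sign}, the numbers $a_p/\gamma_m$ then form a probability distribution on $\{0,\dots,m\}$. The Riemann--Roch theorem expresses the \emph{last} ratio $\gamma_{m-1}/\gamma_m$ in terms of the variance of this distribution, which is at most $m^2/4$. On the other hand, the sequence $(\gamma_i)$ is log-concave, so the last ratio is the largest one.

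This argument says nothing when $\gamma_m=0$, since a log-concave sequence may end with zeros. To exclude this we need the following result.

\begin{theorem}\label{key}
Suppose that $K_M^m>0$. Then:
\begin{enumerate}
\item $M$ is projective and $K_M$ is ample;
\item $X$ carries a smooth, bounded, strictly plurisubharmonic function;
\item $a_m>0$, and hence $\gamma_m>0$.
\end{enumerate}
\end{theorem}

We prove Theorem \ref{key} in Section \ref{s3}, Theorem \ref{main} in Section \ref{s4}, and Theorem \ref{finite} in Section \ref{s5}.

\section{Bounded plurisubharmonic functions}\label{s3}

Throughout this section we assume that $K_M^m>0$. Point (1) of Theorem \ref{key} is well known. The canonical bundle is semipositive with positive top self-intersection, hence big. So $M$ is Moishezon, and being K\"ahler it is projective. An aspherical K\"ahler manifold contains no rational curves, and a projective manifold of general type without rational curves has ample canonical bundle (see \cite{WY}, \cite{DT}).

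In negative curvature, bounded plurisubharmonic functions can be obtained from the distance function, as in the work of Greene and Wu \cite{GW}. Here $X$ may contain flats, and even open flat regions. However, $\mathbb C^m$ is exactly the borderline case: $\log|z|$ is plurisubharmonic, and its Levi form degenerates only in the radial direction. It will be enough to improve on the Euclidean estimate by a fixed amount in this one direction. We will obtain the improvement from the curvature where the Ricci curvature is large, and from the ampleness of $K_M$ where it is small.

\subsection*{Two curvature estimates}
Let $\mathcal R$ be the curvature tensor, viewed as a symmetric bilinear form on bivectors. We choose the sign so that $k(v,w)=\mathcal R(v\wedge w,v\wedge w)$ is the sectional curvature when $v,w$ are orthonormal. Fix $\kappa>0$ such that all sectional curvatures lie in $[-\kappa,0]$, and put
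$$H(v)=k(v,Jv),\qquad B(v,w)=\mathcal R(v\wedge Jv,w\wedge Jw)=k(v,w)+k(v,Jw).$$
In this section constants may depend on $(M,g)$. None of them enters the final estimates.

The next inequality is a known feature of non-positively curved K\"ahler metrics (compare \cite{Z}). We include its short proof.

\begin{lem}\label{alg}
We have $B(v,w)^2\le H(v)H(w)$ for all $v,w$. Hence every unit vector $v$ satisfies $|\Ric(v,v)|\le m\sqrt{\kappa\,|H(v)|}$.
\end{lem}

\begin{proof}
For $s\in\R$,
$$(v+sw)\wedge(Jv-sJw)=v\wedge Jv-s^2\,w\wedge Jw+s\,(w\wedge Jv-v\wedge Jw).$$
The last term lies in the kernel of $\mathcal R$, because $\mathcal R(Jx\wedge Jy,\cdot)=\mathcal R(x\wedge y,\cdot)$. The left-hand side is decomposable, so
$$H(v)-2s^2B(v,w)+s^4H(w)\le0 .$$
As $H$ and $B$ are non-positive, this says that $2s^2|B(v,w)|\le|H(v)|+s^4|H(w)|$ for all $s$, which proves the first claim. The second follows from $\Ric(v,v)=\sum_jB(v,e_j)$, where $e_1,\dots,e_m$ is a unitary basis.
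\end{proof}

Fix $o\in X$ and put $r=d(o,\cdot)$. By Hessian comparison there is a constant $C$ such that
\begin{equation}\label{hess}
\Hess(r^2/2)\ge g\ \text{ on }X,\qquad 0\le\Hess r\le Cg\ \text{ on }\{r\ge1\}.
\end{equation}

\begin{lem}\label{jac}
For every $b>0$ there is $b'>0$ with the following property. If $r(x)\ge1$ and the vector $v=\nabla r(x)$ satisfies $|\Ric(v,v)|\ge b$, then $\Hess r(Jv,Jv)\ge b'$.
\end{lem}

\begin{proof}
By Lemma \ref{alg}, $H(v)\le-a$, where $a=b^2/(m^2\kappa)$. Let $\sigma\colon[0,\ell]\to X$ be the unit speed geodesic from $o$ to $x$. Let $Y$ be the Jacobi field along $\sigma$ with $Y(0)=0$ and $Y(\ell)=Jv$. Then
$$\Hess r(Jv,Jv)=\int_0^\ell\big(|Y'|^2-k(\dot\sigma,Y)\big)\,dt,$$
and both terms of the integrand are non-negative.

By \eqref{hess} we have $|Y'(\ell)|\le C$, so the Jacobi equation bounds $|Y|$ and $|Y'|$ on $[\ell-1,\ell]$ independently of $x$. The curvature tensor and its covariant derivative are bounded. Hence $t\mapsto k(\dot\sigma,Y)$ is $D$-Lipschitz on $[\ell-1,\ell]$, with $D>0$ independent of $x$. Its value at $\ell$ is $H(v)\le-a$. It is therefore at most $-a/2$ on an interval of length $\min\{1,a/(2D)\}$, and the conclusion follows.
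\end{proof}

\subsection*{Perturbing the squared distance}
For a smooth real function $f$ and a tangent vector $w$ we write
\begin{align*}
L_f(w)&=\Hess f(w,w)+\Hess f(Jw,Jw)=2\,\ddb f(w,Jw),\\
N_f(w)&=df(w)^2+df(Jw)^2 .
\end{align*}
Both expressions are unchanged when $w$ is multiplied by a unit complex number. For a function $\xi$ of one variable,
\begin{equation}\label{comp}
L_{\xi\circ f}=\xi'(f)\,L_f+\xi''(f)\,N_f .
\end{equation}

Since $K_M$ is ample, $-\rho$ is cohomologous to a K\"ahler form $\omega_K$. By the $\partial\bar\partial$-lemma, $\omega_K+\rho=2\,\ddb\psi$ for a smooth real function $\psi$ on $M$, which we lift to $X$. Thus $\psi$ and $d\psi$ are bounded, and there are $c,C_1>0$ such that every unit vector $w$ satisfies
\begin{equation}\label{psi}
L_\psi(w)\ge c+\Ric(w,w),\qquad |L_\psi(w)|\le C_1 .
\end{equation}

\begin{lem}\label{gain}
There are $\varepsilon>0$, $\delta\in(0,1]$ and $R\ge1$ such that the function $u=r^2/2+\varepsilon\psi$ satisfies
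$$L_u(w)\ge2N_r(w)+\delta$$
for every unit vector $w$ based at a point of $\{r\ge R\}$.
\end{lem}

\begin{proof}
Let $w$ be a unit vector at a point of $\{r\ge1\}$. Put $v=\nabla r$ and $\theta=N_r(w)\in[0,1]$. After multiplying $w$ by a unit complex number, we may assume that $\langle w,v\rangle=\sqrt\theta$. Then $|w-v|^2\le2(1-\theta)$.

Let $b'$ be given by Lemma \ref{jac} for $b=c/4$. The quadratic forms $\Ric$ and $L_r$ are uniformly bounded on $\{r\ge1\}$. So there is $\eta\in(0,1)$, independent of the point, such that $\theta\ge1-\eta$ implies
\begin{equation}\label{close}
|\Ric(w,w)-\Ric(v,v)|\le c/4,\qquad |L_r(w)-L_r(v)|\le b'/2 .
\end{equation}
We set $\varepsilon=\eta/C_1$ and $R=\max\{1,8/b'\}$, and assume that $r\ge R$. Then $|\varepsilon L_\psi(w)|\le\eta$. By \eqref{hess} and \eqref{comp} we also have
$$L_{r^2/2}(w)\ge2,\qquad L_{r^2/2}(w)\ge r\,L_r(w).$$
We distinguish three cases.
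\begin{enumerate}
\item If $\theta\le1-\eta$, then $L_u(w)\ge2-\eta\ge2\theta+\eta$.
\item If $\theta\ge1-\eta$ and $|\Ric(v,v)|\le c/4$, then $L_\psi(w)\ge c/2$ by \eqref{psi} and \eqref{close}. Hence $L_u(w)\ge2+\varepsilon c/2\ge2\theta+\varepsilon c/2$.
\item If $\theta\ge1-\eta$ and $|\Ric(v,v)|\ge c/4$, then $L_r(v)\ge b'$ by Lemma \ref{jac}, and $L_r(w)\ge b'/2$ by \eqref{close}. Hence $L_u(w)\ge rb'/2-\eta\ge3\ge2\theta+1$.
\end{enumerate}
So we may take $\delta=\min\{\eta,\varepsilon c/2\}$.
\end{proof}

We can now prove point (2) of Theorem \ref{key}. Since $\psi$ and $d\psi$ are bounded, $u$ is a smooth exhaustion function, and
$$\frac{N_u(w)}u=2N_r(w)+O(1/r)$$
uniformly over unit vectors $w$. After increasing $R$, on $\{r\ge R\}$ we therefore have $u>0$ and $N_u(w)/u\le2N_r(w)+\delta/2\le3$. Put $\alpha=\delta/12$. By \eqref{comp} and Lemma \ref{gain}, on $\{r\ge R\}$ we get
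$$L_{-u^{-\alpha}}(w)=\alpha u^{-\alpha-1}\Big(L_u(w)-(1+\alpha)\frac{N_u(w)}u\Big)\ge\alpha u^{-\alpha-1}\Big(\frac\delta2-3\alpha\Big)>0 .$$

Choose $T>0$ larger than the maximum of $u$ on $\{r\le R\}$. Let $\xi\colon\R\to\R$ be a smooth convex function which vanishes on $(-\infty,-T^{-\alpha}]$ and has positive derivative elsewhere. Define $\varphi_0=\xi(-u^{-\alpha})$ on $\{u>T\}$ and $\varphi_0=0$ on $\{u\le T\}$. This function is smooth, bounded and plurisubharmonic. It is strictly plurisubharmonic outside the compact set $\{u\le T\}$. Since $\Gamma$ is infinite and acts properly, some $\tau\in\Gamma$ moves this set off itself. Then
$$\varphi=\varphi_0+\varphi_0\circ\tau$$
is bounded and strictly plurisubharmonic on all of $X$.

\subsection*{Square-integrable holomorphic forms}
The passage from (2) to (3) is a standard application of the $L^2$-estimates of H\"ormander and Demailly, which we use in the following form.

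\begin{theorem}[\cite{D82}]\label{horm}
Let $Y$ be a Stein manifold of dimension $m$ with a K\"ahler form $\omega'$. Let $\Phi$ be a plurisubharmonic function with $\ddb\Phi\ge\omega'$. If $\beta$ is a $\bar\partial$-closed $(m,1)$-form with $\int_Y|\beta|_{\omega'}^2e^{-\Phi}\dvol_{\omega'}<\infty$, then $\beta=\bar\partial\sigma$ for an $(m,0)$-form $\sigma$ with $\int_Y|\sigma\wedge\bar\sigma|\,e^{-\Phi}<\infty$.
\end{theorem}

The manifold $X$ is Stein, because $r^2$ is a strictly plurisubharmonic exhaustion. Take a holomorphic chart $z$ onto the unit ball of $\mathbb C^m$. Let $\zeta\geq0$ be a smooth function with compact support in the chart and equal to $1$ near $z=0$. Put $dz=dz_1\wedge\dots\wedge dz_m$ and
$$\omega'=\ddb\varphi,\qquad\Phi=A\varphi+m\,\zeta\log|z|^2,\qquad\beta=\bar\partial(\zeta\,dz).$$
For large $A$ we have $\ddb\Phi\ge\omega'$. The support of $\beta$ is compact and does not contain $z=0$, so Theorem \ref{horm} provides a form $\sigma$.

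This form is holomorphic near $z=0$. It vanishes at $z=0$, since $|z|^{-2m}$ is not locally integrable there. It is square-integrable, since $\Phi$ is bounded above and the $L^2$-norm of an $(m,0)$-form does not depend on the metric. So $\zeta\,dz-\sigma$ is a non-zero square-integrable holomorphic $m$-form on $X$. Hence $a_m>0$, and $\gamma_m\ge a_m>0$ by \eqref{serre} and \eqref{sign}. This completes the proof of Theorem \ref{key}.

\section{Proof of the uniform Proportionality Principle}\label{s4}

\subsection*{The last ratio}
We begin by comparing the last two terms of \eqref{chain}.

\begin{prop}\label{last}
We have $\gamma_{m-1}\le\frac{m(3m-1)}2\,\gamma_m$.
\end{prop}

\begin{proof}
We first recall how the identity of Libgober and Wood \cite{LW} is obtained. Let $x_1,\dots,x_m$ be the Chern roots of the tangent bundle, and let $c_j$ be its Chern classes. The Hirzebruch--Riemann--Roch theorem gives
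$$\sum_p\chi(M,\Omega_M^p)\,y^p=\int_M\prod_{j=1}^m\frac{x_j(1+ye^{-x_j})}{1-e^{-x_j}} .$$
Put $y=s-1$ and $q(x)=x/(e^x-1)=1-x/2+x^2/12+\cdots$. Then
$$(-1)^m\sum_pa_p(1-s)^p=\int_M\prod_{j=1}^m\big(x_j+s\,q(x_j)\big).$$
In the integrand, the part of degree $m$ of the coefficient of $s^2$ is
$$\sum_{i<j}\Big(\frac{x_ix_j}4+\frac{x_i^2+x_j^2}{12}\Big)\prod_{l\ne i,j}x_l=\frac14\binom m2c_m+\frac1{12}\,(c_1c_{m-1}-m\,c_m).$$
Therefore
\begin{equation}\label{lw}
\sum_p\binom p2a_p=\frac{m(3m-5)}{24}\,\gamma_m+\frac1{12}\,\gamma_{m-1}.
\end{equation}

Now $\binom p2+\binom{m-p}2\le\binom m2$. By \eqref{serre} and \eqref{sign}, the left-hand side of \eqref{lw} is thus at most $\frac12\binom m2\gamma_m$. It follows that
$$\gamma_{m-1}\le\Big(3m(m-1)-\frac{m(3m-5)}2\Big)\gamma_m=\frac{m(3m-1)}2\,\gamma_m .\qedhere$$
\end{proof}

\subsection*{Log-concavity}
We need the following case of the theorem of Ross and Toma.

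\begin{theorem}[\cite{RT}]\label{rt}
Let $F$ be an ample vector bundle of rank $d-2$ on a projective manifold $Y$ of dimension $d$. Then the form
$$Q(\alpha,\beta)=\int_Yc_{d-2}(F)\,\alpha\,\beta$$
on $H^{1,1}(Y;\R)$ is non-degenerate and has exactly one positive eigenvalue.
\end{theorem}

Ross and Toma deduce from it that the Chern numbers of an ample bundle are log-concave. We repeat their deduction, and then pass to the nef bundle $\Omega_M$.

\begin{prop}\label{logc}
If $K_M$ is ample, then $\gamma_i^2\ge\gamma_{i-1}\gamma_{i+1}$ for $1\le i\le m-1$.
\end{prop}

\begin{proof}
Let first $E$ be an ample bundle of rank $m$ on a projective $m$-manifold $M'$, and let $h$ be the class of an ample line bundle. The numbers $e_j=\int_{M'}c_j(E)h^{m-j}$ are positive, by the theorem of Bloch and Gieseker (see \cite[Chapter 8]{Laz}).

Choose $\ell$ such that $\ell h$ is very ample. Let $V\subset M'$ be a smooth complete intersection of $m-i-1$ divisors in this class. It is connected, of dimension $i+1$. The manifold $Y=V\times\PP^{m-i+1}$ has dimension $m+2$, and it carries the ample bundle $F=E|_V\boxtimes\mathcal O(1)$ of rank $m$. If $\lambda$ is the hyperplane class of the second factor, then $c_m(F)=\sum_jc_j(E)\lambda^{m-j}$. Hence
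$$\big(Q(h,h),\,Q(h,\lambda),\,Q(\lambda,\lambda)\big)=\ell^{\,m-i-1}\,(e_{i-1},\,e_i,\,e_{i+1}).$$
As $Q(h,h)>0$, Theorem \ref{rt} gives $e_i^2\ge e_{i-1}e_{i+1}$.

Now fix an integer $\nu\ge1$. By the Bloch--Gieseker covering lemma \cite[Theorem 4.1.10]{Laz}, there are a projective manifold $M'$, a finite surjective map $f\colon M'\to M$, and a line bundle $L$ on $M'$ with $L^{\otimes\nu}\cong f^*K_M$. The bundle $L$ is ample and $f^*\Omega_M$ is nef, so $E=f^*\Omega_M\otimes L$ is ample. For $h=f^*K_M$ we have
$$\frac{e_j}{\deg f}=\sum_{l=0}^j\binom{m-l}{j-l}\nu^{\,l-j}\,\gamma_l .$$
The right-hand side tends to $\gamma_j$ as $\nu\to\infty$, and the claim follows.
\end{proof}

\subsection*{The conclusion of the proof}
We first prove \eqref{maineq}. The left inequality is contained in \eqref{chain}, and so is the right one when $K_M^m=0$. Suppose that $K_M^m>0$. By Theorem \ref{key}, $K_M$ is ample and $\gamma_m>0$. By \eqref{chain}, all the $\gamma_i$ are then positive. Propositions \ref{logc} and \ref{last} give
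$$\frac{\gamma_0}{\gamma_1}\le\frac{\gamma_1}{\gamma_2}\le\dots\le\frac{\gamma_{m-1}}{\gamma_m}\le\frac{m(3m-1)}2 .$$
Multiplying the last $m-1$ ratios, we obtain
$$K_M^m=\gamma_1\le\Big(\frac{m(3m-1)}2\Big)^{m-1}\gamma_m,$$
which is \eqref{maineq}.

To bring in the other invariants, we use the family of metrics considered by Wu and Yau \cite{WY}. Here $K_M^m$ may vanish. For every $t>0$ the form $t\omega-\rho$ is K\"ahler. By the theorem of Aubin and Yau \cite{Au,Y}, there is a smooth function $f_t$ such that $\omega_t=t\omega-\rho+\ddb f_t$ is K\"ahler and $\omega_t^m=e^{f_t}\omega^m$. The Ricci form of $\omega_t$ is
$$\rho-\ddb f_t=-\omega_t+t\omega\ \ge\ -\omega_t .$$
The volume of $\omega_t$ is $\frac1{m!}\int_M(t\omega-\rho)^m$. Letting $t\to0$, we find
$$\vol_{\Ric}(M)\le\frac{(2\pi)^m}{m!}\,K_M^m .$$

Let us write $x\preceq y$ when $x$ is at most $y$ times a constant depending only on $m$. The manifold $M$ is aspherical, so Theorem \ref{fol}, the last estimate and \eqref{maineq} yield
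$$|\chi(M)|\ \preceq\ \|M\|_\F\ \preceq\ \vol_{\Ric}(M)\ \preceq\ K_M^m\ \preceq\ |\chi(M)| .$$
By Theorem \ref{dps}, each number $(-1)^mc_{i_1}\cdots c_{i_s}[M]$ lies between $|\chi(M)|$ and $K_M^m$. By \eqref{ricci}, the integral of $\sqrt{\det\Ric}$ is a fixed multiple of $K_M^m$. Finally, $\|M\|\le\|M\|_\F$. This proves Theorem \ref{main}.

Corollary \ref{cor} follows. Indeed, the continuous function $\sqrt{\det\Ric}$ is positive exactly where $\Ric$ is negative definite, and it is at least $\lambda^m$ if $\Ric\le-\lambda g$.

\begin{rem}
Once $K_M$ is known to be ample and $\gamma_m>0$, the proof of \eqref{maineq} uses only \eqref{sign} and the nefness of $\Omega_M$. A K\"ahler hyperbolic manifold is projective and of general type, has no rational curves, and satisfies $a_p>0$ for all $p$ \cite{G91}. So \eqref{maineq} also holds for every K\"ahler hyperbolic manifold with nef cotangent bundle. We do not claim that the constant in \eqref{maineq} is optimal. Quotients of the ball show that it cannot be replaced by anything smaller than $(m+1)^{m-1}$.
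\end{rem}

\section{Finiteness for manifolds of bounded Euler characteristic}\label{s5}

We now deduce Theorem \ref{finite} from \eqref{maineq} by classical arguments of projective geometry. Suppose that $\chi(M)\ne0$. Then $K_M^m>0$ by \eqref{chain}, so $K_M$ is ample. By a theorem of Demailly \cite{D93}, $\ell K_M$ is very ample for an integer $\ell$ depending only on $m$. We denote by $b(Y)$ the sum of the Betti numbers of a space $Y$ over a fixed field.

\begin{prop}\label{betti}
Both $b(M)$ and the rank of $\pi_1(M)$ are at most $K_M^m$ times a constant depending only on $m$.
\end{prop}

\begin{proof}
By Bertini's theorem there is a flag $M=M_m\supset M_{m-1}\supset\dots\supset M_0$ of smooth complete intersections of divisors in $|\ell K_M|$, with $\dim M_j=j$. The set $M_0$ consists of $\ell^mK_M^m$ points.

Let $j\ge1$. The bundle $\Omega_{M_j}$ is a quotient of $\Omega_M|_{M_j}$, so it is nef. Theorem \ref{dps} and the adjunction formula give
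$$|\chi(M_j)|\le K_{M_j}^j=\big(1+(m-j)\ell\big)^j\,\ell^{\,m-j}\,K_M^m .$$
By the Lefschetz hyperplane theorem, $b_i(M_j)\le b_i(M_{j-1})$ for $i<j$. By Poincar\'e duality, the Betti numbers of $M_j$ in degrees other than $j$ therefore add up to at most $2b(M_{j-1})$. The remaining one is at most $|\chi(M_j)|+2b(M_{j-1})$. Hence
$$b(M_j)\le|\chi(M_j)|+4\,b(M_{j-1}),$$
and the bound for every $b(M_j)$ follows by induction.

The Lefschetz theorem also shows that $\pi_1(M_1)\to\pi_1(M)$ is onto. As $M_1$ is a closed orientable surface, the rank of $\pi_1(M)$ is at most $b(M_1)$.
\end{proof}

Together with \eqref{maineq}, this proves the first assertion of Theorem \ref{finite}.

For the second, suppose that $0<|\chi(M)|\le N$. The system $|\ell K_M|$, followed if necessary by a generic projection, embeds $M$ in $\PP^{2m+1}$. By \eqref{maineq}, the degree of the image is
$$\ell^mK_M^m\le\ell^m\Big(\frac{m(3m-1)}2\Big)^{m-1}N .$$
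The smooth subvarieties of $\PP^{2m+1}$ of given dimension and bounded degree occur as fibres of finitely many smooth projective families over connected bases (see \cite[Chapter I]{Kol}). By Ehresmann's theorem, the fibres of each family are diffeomorphic. This completes the proof of Theorem \ref{finite}.

The hypothesis $\chi(M)\ne0$ cannot be dropped, as the products of an elliptic curve with curves of growing genus show.

\end{document}
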